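\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Anderson localization for random Schr\"odinger operators with heavy-tailed nonlocal diffusion:\\ The bottom of the spectrum}
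\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Anderson localization near the bottom of the spectrum for the fractional Schr\"odinger operator $(-\Delta)^\alpha+V$ with a random alloy-type potential. The result holds on $\R^d$ and on $\Z^d$, for all $d\geq1$, all $\alpha\in(0,1)$ and any strength of the disorder. For each $p<2\alpha$, we obtain strong dynamical localization with the weight $|x|^p$ on an interval of low energies, and we show that the exponent $2\alpha$ is optimal. The same proof covers nondegenerate symmetric jump generators whose kernels are $O(|x|^{-d-\nu})$ for some $\nu>0$, and gives the decay rate for tails ranging from polynomial to almost exponential. The main tool is a truncated weight taken from the theory of accelerating fronts.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Object of study}

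Let $\X$ be either $\R^d$ or $\Z^d$, $d\geq1$, and let $dx$ be the Lebesgue or the counting measure, respectively. We consider in $L^2(\X)$ the random operator
\begin{equation}\label{eq:H}
H=H_0+V,\qquad V(x)=\sum_{j\in\Z^d}q_j\,u(x-j),
\end{equation}
where $-H_0$ generates a nonlocal diffusion:
\begin{equation}\label{eq:H0}
(H_0f)(x)=\mathrm{p.v.}\!\int_\X a(x-y)\bigl(f(x)-f(y)\bigr)\,dy.
\end{equation}
The jump kernel $a\geq0$ is even and may be singular at the origin. The main example is the fractional Laplacian $H_0=(-\Delta)^\alpha$, $\alpha\in(0,1)$. Its kernel is bounded above and below by positive multiples of $|x|^{-d-2\alpha}$; see \cite{GR} for the lattice case.

Throughout the paper, the potential is subject to two assumptions:
\begin{gather}
0\leq u\in L^\infty(\X)\ \textsl{ has compact support, and }\ \int_\X u\,dx>0;\tag{A1}\label{A1}\\
\begin{gathered}
\textsl{the $q_j$ are i.i.d.\ with values in $[0,1]$ and a bounded density $\varrho$,}\\
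\textsl{and }\ \PP(q_0<\eps)>0\ \textsl{ for all }\eps>0.
\end{gathered}\tag{A2}\label{A2}
\end{gather}
A coupling constant of any size can be absorbed in $u$. The supports of the functions $u_j:=u(\cdot-j)$ need not cover $\X$.

The equation $\partial_tf=-Hf$ describes a population which disperses by jumps and dies at the random rate $V$. The equation $\ii\partial_tf=Hf$ describes a quantum particle with long-range hopping in a disordered medium. Almost surely (a.s.), the spectrum of $H$ starts at $0$. Low energies come from rare regions where $V$ is small, and one expects the corresponding states to be trapped in these regions. For $H_0=-\Delta$ this is a classical theorem. We prove it for \eqref{eq:H0}, where a single jump can connect any two traps.

\subsection{Description of results}

For $x\in\Z^d$, let $\chi_x$ be the indicator of $(x+[0,1)^d)\cap\X$; we identify functions with multiplication operators. We write $\|\cdot\|$ for the $L^2$-norm and for the operator norm, and $\|\cdot\|_{\rm HS}$, $\|\cdot\|_{\rm tr}$ for the Hilbert--Schmidt and trace norms. We state the fractional case first.

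\begin{theorem}\label{thm:frac}
Let $d\geq1$, $\alpha\in(0,1)$, $H_0=(-\Delta)^\alpha$, and let \eqref{A1}--\eqref{A2} hold.
\begin{enumerate}
\item For each $p\in(0,2\alpha)$, there exists $E_0>0$ with the following properties. Almost surely, $I:=[0,E_0]$ lies in the spectrum of $H$, and the range of $\one_I(H)$ has an orthonormal basis of eigenfunctions $\psi$ such that
\[
\int_\X|x|^p|\psi(x)|\,dx<\infty.
\]
Moreover,
\[
\EE\sup_{t\in\R}\bigl\||x|^{p/2}e^{-\ii tH}\one_I(H)\chi_0\bigr\|_{\rm HS}^2<\infty.
\]
\item Almost surely, $H$ has eigenvalues arbitrarily close to $0$ with eigenfunctions $\psi\in L^1(\X)$ such that
\[
\int_\X|x|^{2\alpha}|\psi(x)|\,dx=\infty.
\]
\end{enumerate}
\end{theorem}

Thus the low-lying spectrum is pure point, but the localization is not exponential. The borderline weight $|x|^{2\alpha}$ is the first power which is not integrable at infinity against the jump kernel. Section~\ref{sec:general} extends this principle to other kernels. There we estimate the eigenfunction correlator
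\begin{equation}\label{eq:Q}
Q(x,y;I):=\sum_{\la\in I}\|\chi_x\Pi_\la\chi_y\|_{\rm tr},\qquad x,y\in\Z^d,
\end{equation}
where $\Pi_\la:=\one_{\{\la\}}(H)$, and we ask for which weights $v$
\begin{equation}\label{eq:goal}
\EE\sum_{x\in\Z^d}v(x)\,Q\bigl(x,0;[0,E_0]\bigr)<\infty.
\end{equation}

\begin{example}\label{ex:table}
Let $a$ satisfy \eqref{A3}--\eqref{A4} below and be comparable, for large $|x|$, with a function from the first column. Here $\mu>0$, $\sigma>1$, $\theta\in(0,1)$.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|}\hline
$a(x)$ & $v(x)$ for large $|x|$\\\hline
$|x|^{-d-\mu}$ & $|x|^{c\mu}$\\\hline
$\exp\bigl(-(\log|x|)^\sigma\bigr)$ & $\exp\bigl(c(\log|x|)^\sigma\bigr)$\\\hline
$\exp\bigl(-|x|^\theta\bigr)$ & $\exp\bigl(c|x|^\theta\bigr)$\\\hline
$\exp\bigl(-|x|(\log|x|)^{-\sigma}\bigr)$ & $\exp\bigl(c|x|(\log|x|)^{-\sigma}\bigr)$\\\hline
\end{tabular}
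\end{center}
In each row, the spectrum is pure point near $0$. If $0<c<1$, then \eqref{eq:goal} holds for some $E_0>0$. If $c\geq1$, then \eqref{eq:goal} fails for every $E_0>0$. See the Appendix for the verification.
\end{example}

\subsection{Overview of literature}

For $H_0=-\Delta$, localization near the bottom of the spectrum is known by multiscale analysis, see e.g.\ \cite{FS,HM,CH}, and by the fractional moment method \cite{AM,ASFH}. The latter was carried over to $\R^d$ in \cite{AENSS,BNSS}; see \cite{AW} for a general account. Exponentially decaying hopping on $\Z^d$ was treated near the band edges in \cite{Kl}.

For heavy-tailed hopping, the localization results known to us concern the lattice. Aizenman and Molchanov \cite{AM} proved pure point spectrum at large disorder or at extreme energies, provided that $\sum_x|a(x)|^s<\infty$ for a suitable $s<1$; see also \cite{A94} for another perturbative regime. The large disorder result was refined for the discrete fractional Laplacian in \cite{DMR}. Jak\v{s}i\'c and Molchanov \cite{JM} considered $d=1$ and kernels decaying faster than $|x|^{-8}$. The multiscale analysis of \cite{Shi} works at large disorder and needs a decay exponent much larger than $d$, whereas $d+2\alpha$ can be arbitrarily close to $d$. Yeung and Oono \cite{YO} conjectured that localized states decay at the rate of the hopping term. Upper bounds in this direction, for log-power tails and large disorder, are given in \cite{SWY}. For decaying deterministic potentials, the link between the jump kernel and the decay of eigenfunctions goes back to \cite{CMS}; see also \cite{KL}.

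The usual first step towards localization at a spectral edge is a Lifshitz tail for the density of states. For nonlocal operators it was obtained by \=Okura \cite{Ok} for Poisson potentials, by Kaleta and Pietruska-Pa\l uba \cite{KP1,KP2} for \eqref{eq:H} on $\R^d$, and by Gebert and Rojas-Molina \cite{GR} on $\Z^d$. The second step, localization itself, was left open there. The standard arguments pass from a box to the whole space at the price of powers of the size of the box, and a tail of order $|x|^{-d-2\alpha}$ is too heavy to pay this price. To our knowledge, Theorem~\ref{thm:frac} is the first localization result for the fractional Laplacian with an alloy-type potential on $\R^d$. On $\Z^d$, it appears to be the first one which holds at arbitrary disorder.

The idea which we use to handle the tail comes from a different subject. In their study of accelerating fronts, Finkelshtein, Kondratiev and Tkachov \cite[Section~3.1]{FKT} take a power $b^\gamma$, $\gamma<1$, of the tail $b$ of the kernel and cut it off at a small level. The resulting function $\min\{\eps,b^\gamma\}$ is almost superharmonic for the jump operator, so the linear evolution can be estimated in the corresponding weighted norm at almost no cost. Their lower bounds rest on the fact that a long-tailed function is asymptotically unchanged by a convolution \cite[Section~4.2]{FKT}. We use the first idea in Subsection~\ref{subsec:weights} and the second one in Proposition~\ref{prop:mean}.

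Several other ingredients are adapted from earlier work. These are the conjugation of a resolvent by a weight \cite{CT}, the comparison with an operator which has a spectral gap (cf.\ \cite{A94,FK}), spectral averaging \cite{CH}, fractional moments \cite{AM} and resampling \cite{AENSS}. The passage from fractional to second moments follows an idea of Graf \cite{Gr}. We prove all the versions that we need.

Section~\ref{sec:general} contains the general theorems, and Section~\ref{sec:scheme} explains how they are proved. The auxiliary estimates are collected in Section~\ref{sec:tools}, and the proofs are completed in Section~\ref{sec:proofs}. The Appendix deals with the location of the spectrum and with Example~\ref{ex:table}.

\section{Assumptions and general results}\label{sec:general}

\subsection{Further assumptions}

We assume that
\begin{gather}
a\geq0\ \textsl{ is even, and }\ \int_\X\min\{1,|y|^2\}\,a(y)\,dy<\infty;\tag{A3}\label{A3}\\
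\begin{gathered}
\textsl{there is $\rho>0$ such that $a(y)\geq\rho$ for $0<|y|\leq\rho$ if $\X=\R^d$,}\\
\textsl{and for $|y|=1$ if $\X=\Z^d$.}
\end{gathered}\tag{A4}\label{A4}
\end{gather}
Then $H_0$ is defined as the Fourier multiplier with the symbol
\[
\Psi(\xi)=\int_\X(1-\cos\xi\cdot y)\,a(y)\,dy.
\]
Its quadratic form is
\[
h_0[f]=\frac12\iint_{\X\times\X}a(x-y)|f(x)-f(y)|^2\,dx\,dy,
\]
and the form domain consists of all $f\in L^2(\X)$ with $h_0[f]<\infty$. By \eqref{A3}, this domain is invariant under multiplication by bounded Lipschitz functions. The potential $V$ is bounded and nonnegative, so $H\geq0$ is self-adjoint on the domain of $H_0$. Scalar products are linear in the second argument.

\begin{lemma}\label{le:spectrum}
Let \eqref{A1}--\eqref{A4} hold. Then, a.s., the spectrum of $H$ contains $[0,\sup\Psi)$.
\end{lemma}

The proof is in the Appendix.

\begin{definition}
A function $v(x)=e^{\varphi(|x|)}$ is an \emph{admissible weight} if $\varphi:[0,\infty)\to[0,\infty)$ is concave and Lipschitz, $\varphi(0)=0$, and $\varphi(t)/t\to0$ as $t\to\infty$.
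\end{definition}

Such a $\varphi$ is nondecreasing and subadditive, and its slope on $[r,\infty)$ is at most $\varphi(r)/r$. Hence an admissible weight is submultiplicative and long-tailed:
\begin{equation}\label{eq:submult}
v(x+y)\leq v(x)v(y),\qquad \lim_{|y|\to\infty}\frac{v(x+y)}{v(y)}=1,\qquad x,y\in\X.
\end{equation}
The only restriction on the tail of $a$ is that, for an admissible weight $v$ (possibly $v\equiv1$) and some $M,\nu>0$,
\begin{equation}
a(y)v(y)\leq M|y|^{-d-\nu},\qquad |y|\geq1.\tag{B}\label{B}
\end{equation}

\subsection{General results}

\begin{theorem}\label{thm:upper}
Let \eqref{A1}--\eqref{A4} and \eqref{B} hold, and let $\gamma\in(0,1)$. Then there exists $E_0>0$ such that the spectrum of $H$ in $I=[0,E_0]$ is a.s.\ pure point, and
\begin{equation}\label{eq:main}
\EE\sum_{x\in\Z^d}v(x)^\gamma\,Q(x,0;I)<\infty.
\end{equation}
In particular, the range of $\one_I(H)$ has a.s.\ an orthonormal basis of eigenfunctions $\psi$ with $v^\gamma\psi\in L^1(\X)$, and
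\begin{equation}\label{eq:dyn}
\EE\sup_{t\in\R}\bigl\|v^{\gamma/2}e^{-\ii tH}\one_I(H)\chi_0\bigr\|^2_{\rm HS}<\infty.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:lower}
Let \eqref{A1}--\eqref{A4} and \eqref{B} hold. Let $v_*$ be an admissible weight such that
\begin{equation}\label{eq:diverge}
\int_{|y|>1}a(y)v_*(y)\,dy=\infty.
\end{equation}
Then, for every $E>0$,
\[
\EE\sum_{x\in\Z^d}v_*(x)\,Q\bigl(x,0;[0,E]\bigr)=\infty,
\]
and a.s.\ $H$ has an eigenvalue in $[0,E]$ with an eigenfunction $\psi\in L^1(\X)$ such that $v_*\psi\notin L^1(\X)$.
\end{theorem}

\begin{remark}
The number $E_0$ given by our proof depends on $\gamma$. Theorem~\ref{thm:lower} concerns some of the low-lying eigenfunctions, and we do not claim it for all of them. The kernel $a$ may be integrable, so that $H_0$ is bounded; no local compactness of the resolvent is used.
\end{remark}

\section{Scheme of the proof}\label{sec:scheme}

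\subsection{Upper estimates}\label{subsec:schemeupper}

We begin by fixing the parameters. Replacing $v$ by $v(x)(1+|x|)^{\nu/2}$ and $\nu$ by $\nu/2$, we keep \eqref{B} with another $M$ and only strengthen \eqref{eq:main}. So we may and will assume that
\begin{equation}\label{eq:vlarge}
v(x)\geq(1+|x|)^\nu.
\end{equation}
Fix $s\in(0,1)$ so close to $1$ that
\begin{equation}\label{eq:s}
s\Bigl(d+\frac\nu2\Bigr)>d,\qquad \gamma(2-s)+\frac{(1-s)(d+1)}{\nu}\leq s.
\end{equation}

Let $\ell$ be an even integer such that $\supp u\subset(-\ell/4,\ell/4)^d$. Set $\LL:=\ell\Z^d$ and, for $i\in\LL$,
\[
\La_i:=\bigl(i+[-\tfrac\ell2,\tfrac\ell2)^d\bigr)\cap\X,\qquad
\Gamma_i:=\bigl\{j\in\Z^d:|j-i|_\infty\leq\tfrac\ell4\bigr\}.
\]
Then $\supp u_j\subset\La_i$ for $j\in\Gamma_i$, and $(\ell/4)^d\leq\#\Gamma_i\leq\ell^d$. We write
\[
\|f\|_{(i)}:=\|\one_{\La_i}f\|.
\]
Unless stated otherwise, constants $c,C>0$ depend only on $d,a,u,\varrho,v,M,\nu,s$, and not on $\ell$.

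\begin{definition}
Let $q_*:=1/(2\|\varrho\|_\infty)$. A point $i\in\LL$ is \emph{bad} if $q_j<q_*$ for all $j\in\Gamma_i$.
\end{definition}

Since $\PP(q_0<q_*)\leq\frac12$, we have
\begin{equation}\label{eq:bad}
\PP(i\text{ is bad})\leq2^{-(\ell/4)^d}.
\end{equation}
For $S\subset\LL$, define the bounded operator
\[
P_Sf:=\sum_{i\in S}\langle u_i,f\rangle\,u_i .
\]
In Proposition~\ref{prop:gap} we show that
\begin{equation}\label{eq:gap}
H+P_S\geq4\delta,\qquad\delta:=c_0\,\ell^{-2d-2},
\end{equation}
with a constant $c_0>0$, whenever $S$ contains all bad points. Thus one rank-one term per bad cube opens a spectral gap. The truncated weights then give a deterministic bound for the resolvent of $H+P_S$ in a weighted $\ell^s$-space, and this bound is only polynomial in $\ell$ (Proposition~\ref{prop:CT}).

Removing the rank-one terms produces a linear inequality for the fractional moments of
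\[
G(z):=(H-z)^{-1},
\]
in which every step passes through a bad cube. The factor \eqref{eq:bad} beats all powers of $\ell$, and no restriction of $H$ to a box is needed. The outcome is the following statement.

\begin{theorem}\label{thm:FM}
If $\ell$ is large enough, then
\[
\sup_{\re z\leq2\delta,\ \im z>0}\ \sum_{k\in\LL}v(k)^s\,\EE\|G(z)u_0\|_{(k)}^s<\infty.
\]
\end{theorem}

Let $\mu_{ij}:=\langle u_i,\one_{(\cdot)}(H)u_j\rangle$, $i,j\in\LL$, be the complex spectral measures, and let $|\mu_{ij}|$ be their total variations. A second resampling turns Theorem~\ref{thm:FM} into an estimate for these measures.

\begin{proposition}\label{prop:measures}
Let $\ell$ be as in Theorem~\ref{thm:FM}, and let $I=[0,\delta]$. Then
\[
\EE\sum_{k\in\LL}v(k)^\gamma\,|\mu_{k0}|(I)<\infty.
\]
\end{proposition}

Finally, by \eqref{eq:gap} with $S=\LL$, a state of energy at most $\delta$ is controlled by its scalar products with the functions $u_i$, $i\in\LL$. This will give Theorem~\ref{thm:upper} with $E_0=\delta$.

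\subsection{Lower estimates}

An eigenfunction with nonzero total mass acts at large distances as a point source, and one jump carries this mass to infinity.

\begin{proposition}\label{prop:mean}
Let $v_*$ be admissible and satisfy \eqref{eq:diverge}. If $H\psi=\la\psi$ and $v_*\psi\in L^1(\X)$, then $\int_\X\psi\,dx=0$.
\end{proposition}

It remains to exclude the possibility that all low-lying eigenfunctions have zero mass. This follows from the positivity of the semigroup $e^{-tH}$.

\begin{proposition}\label{prop:positive}
Let $E_0$ be given by Theorem~\ref{thm:upper}, and let $0<E\leq E_0$. Then
\[
\EE\int_\X\bigl(\one_{[0,E]}(H)\chi_0\bigr)(x)\,dx>0,
\]
where $\chi_0$ is regarded as an element of $L^2(\X)$.
\end{proposition}

\section{Technical tools}\label{sec:tools}

\subsection{Truncated weights}\label{subsec:weights}

Set $\Phi(t):=2\cosh t-2$, so that $\Phi(\log(A/B))=(A-B)^2/(AB)$ for $A,B>0$. For a kernel $b\geq0$ and a function $w>0$, define
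\[
D_b(w;g):=\frac12\iint b(x-y)\,\Phi\Bigl(\log\frac{w(x)}{w(y)}\Bigr)|g(x)||g(y)|\,dx\,dy.
\]
This will be the error made when the form $h_0$ is conjugated by $w$. Put
\[
m_R(x):=\max\{1,|x|/R\},\qquad\beta:=\frac{d+\nu}{2},\qquad\kappa:=\min\{1,\nu\}.
\]

\begin{lemma}\label{le:schur}
Let $b$ satisfy \eqref{A3} in place of $a$, and let $b(y)=O(|y|^{-d-\nu})$ for $|y|\geq1$. Then there exists $C=C(b,d,\nu)$ such that
\[
D_b(m_R^\beta;g)\leq CR^{-\kappa}\|g\|^2,\qquad R\geq2,\ g\in L^2(\X).
\]
\end{lemma}

\begin{proof}
Write $m=m_R$. We apply the Schur test with the function $m^{-d/2}$. The kernel is symmetric, so it suffices to show that
\begin{equation}\label{eq:schur}
\int_\X b(x-y)\,\Phi\Bigl(\beta\log\frac{m(x)}{m(y)}\Bigr)\Bigl(\frac{m(x)}{m(y)}\Bigr)^{d/2}dy\leq CR^{-\kappa},\qquad x\in\X.
\end{equation}
Fix $x$ and set $T:=Rm(x)\geq R$. Since $m$ is $R^{-1}$-Lipschitz,
\[
\Bigl|\frac{m(y)}{m(x)}-1\Bigr|\leq\frac{|x-y|}{T}.
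\]
Hence the region $|x-y|\leq T/2$ contributes to \eqref{eq:schur} at most
\[
CT^{-2}\int_{|y|\leq T}|y|^2b(y)\,dy\leq CT^{-\kappa}.
\]
For $|x-y|>T/2$, we use $\Phi(t)\leq e^t+e^{-t}$. The integrand is then at most
\[
b(x-y)\biggl(\frac{\omega(y)}{\omega(x)}+\Bigl(\frac{m(y)}{m(x)}\Bigr)^{\nu/2}\biggr),
\qquad
\omega(y):=\min\bigl\{1,(R/|y|)^{d+\nu/2}\bigr\}.
\]
The function $\omega$ is a truncated fractional power of the tail, as in \cite{FKT}. Since $\int_\X\omega\,dy\leq CR^d$,
\[
\int_{|x-y|>T/2}b(x-y)\frac{\omega(y)}{\omega(x)}\,dy\leq CT^{-d-\nu}m(x)^{d+\nu/2}R^d\leq CR^{-\nu}.
\]
In the second term, $m(y)/m(x)\leq3|x-y|/T$. Its contribution is therefore at most
\[
CT^{-\nu/2}\int_{|y|>T/2}|y|^{-d-\nu/2}\,dy\leq CT^{-\nu}.
\]
This proves \eqref{eq:schur}.
\end{proof}

Next we truncate the weight $v=e^{\varphi(|\cdot|)}$. For $r>0$, let
\[
W_r(x):=\max\bigl\{1,e^{-\varphi(r)}v(x)\bigr\},\qquad\eps_r:=\varphi(r)/r.
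\]
Up to a constant factor, $1/W_r$ is the function $\min\{e^{-\varphi(r)},1/v\}$. By the properties of $\varphi$, we have $e^{-\varphi(r)}v\leq W_r\leq v$ and
\begin{equation}\label{eq:W}
\Bigl|\log\frac{W_r(x)}{W_r(y)}\Bigr|\leq\min\bigl\{\varphi(|x-y|),\ \eps_r|x-y|\bigr\}.
\end{equation}

\begin{proposition}\label{prop:weights}
Let $b$ satisfy \eqref{A3} and \eqref{B} in place of $a$. Then there exist $C_1>0$ and numbers $\sigma_r$, with $\sigma_r\to0$ as $r\to\infty$, such that the following holds. For all $R\geq2$, $r>0$, $x_1,x_2\in\X$ and
\[
w(x)=m_R(x-x_1)^\beta\,W_r(x-x_2),
\]
we have $D_b(w;g)\leq(C_1R^{-\kappa}+\sigma_r)\|g\|^2$ for all $g\in L^2(\X)$.
\end{proposition}

\begin{proof}
Since $\Phi(t)=4\sinh^2(t/2)$, the addition formula for $\sinh$ yields
\[
\Phi(t_1+t_2)\leq2\Phi(t_1)\cosh^2\tfrac{t_2}2+2\Phi(t_2)\cosh^2\tfrac{t_1}2=2\Phi(t_1)\cosh t_2+2\Phi(t_2).
\]
Let $t_1$ and $t_2$ be the increments of the logarithms of the two factors of $w$ between $x$ and $y$. By \eqref{eq:W}, $\cosh t_2\leq v(x-y)$. Young's inequality then gives
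\[
D_b(w;g)\leq2D_{bv}\bigl(m_R(\cdot-x_1)^\beta;g\bigr)+\sigma_r\|g\|^2,
\]
where
\[
\sigma_r:=\int_\X b(y)\,\Phi\bigl(\min\{\varphi(|y|),\eps_r|y|\}\bigr)\,dy.
\]
Lemma~\ref{le:schur} applies to the kernel $bv$. Next, $\Phi(\varphi(|y|))$ is at most $C|y|^2$ for $|y|\leq1$, and at most $v(y)$ for $|y|\geq1$. Since $\eps_r\to0$, dominated convergence shows that $\sigma_r\to0$.
\end{proof}

\subsection{Operators with a spectral gap}

\begin{proposition}\label{prop:gap}
There exists $c_0>0$, independent of $\ell$, such that \eqref{eq:gap} holds for every realization of $(q_j)$ and every $S\subset\LL$ which contains all bad points.
\end{proposition}

\begin{proof}
Let $h_i[f]$ be the part of $h_0[f]$ which comes from $\La_i\times\La_i$, so that $h_0\geq\sum_{i\in\LL}h_i$. We first show that
\begin{equation}\label{eq:poincare}
\iint_{\La_i\times\La_i}|f(x)-f(y)|^2\,dx\,dy\leq C\ell^{2d+2}h_i[f].
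\end{equation}
If $\X=\R^d$, split $\La_i$ into congruent cubes of a fixed size, so small that the union of two adjacent ones has diameter at most $\rho$. If $\X=\Z^d$, split $\La_i$ into points. By \eqref{A4}, the mean of $|f(x)-f(y)|^2$ over a product of two equal or adjacent pieces is at most $Ch_i[f]$. Any two pieces are joined by a chain of at most $C\ell$ such steps. By the Cauchy--Schwarz inequality, the mean over the product of any two pieces is thus at most $C\ell^2h_i[f]$. This gives \eqref{eq:poincare}.

For $j\in\Gamma_i$ and $x\in\La_i$, we have
\[
f(x)\int_\X u\,dy=\langle u_j,f\rangle+\int_{\La_i}u_j(y)\bigl(f(x)-f(y)\bigr)\,dy.
\]
Together with \eqref{eq:poincare}, this implies
\begin{equation}\label{eq:local}
\|f\|_{(i)}^2\leq C\ell^{2d+2}\bigl(h_i[f]+|\langle u_j,f\rangle|^2\bigr).
\end{equation}
If $i\in S$, we take $j=i$. If $i\notin S$, we take $j\in\Gamma_i$ with $q_j\geq q_*$, and then
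\[
|\langle u_j,f\rangle|^2\leq\|u\|_{L^1}\int_\X u_j|f|^2\,dx\leq C\int_{\La_i}V|f|^2\,dx.
\]
Summation of \eqref{eq:local} over $i\in\LL$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:CT}
There exist $C,N>0$, independent of $\ell$, and $r=r(\ell)>0$ such that the following holds with $W:=W_r$ and $K:=C\ell^N$. Let $S\subset\LL$ contain all bad points, let $\re z\leq2\delta$, and let $i,i_0\in\LL$. Then
\begin{equation}\label{eq:CT}
\sum_{k\in\LL}W(k-i_0)^s\,\bigl\|(H+P_S-z)^{-1}u_i\bigr\|_{(k)}^s\leq K\,W(i-i_0)^s.
\end{equation}
\end{proposition}

\begin{proof}
The functions $u_k$, $k\in\LL$, have disjoint supports. Hence the kernel
\[
p_S(x,y)=\sum_{k\in S}u_k(x)u_k(y)
\]
of $P_S$ is at most $\|u\|_\infty^2\one_{\{|x-y|\leq L\}}$, where $L$ is the diameter of $\supp u$. We will apply Proposition~\ref{prop:weights} to
\[
b(y):=a(y)+\|u\|_\infty^2\one_{\{|y|\leq L\}},
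\]
which does not depend on $\ell$. Set $R:=\max\{\sqrt d\,\ell,(2C_1/\delta)^{1/\kappa}\}$, and choose $r$ so large that $\sigma_r\leq\delta/2$ and $\eps_r\sqrt d\,\ell\leq1$. Define
\[
w(x):=m_R(x-i)^\beta\,W(x-i_0),\qquad w_n:=\min\{w,n\}.
\]
Each $w_n$ is bounded and Lipschitz. The increments of $\log w_n$ are not larger in absolute value than those of $\log w$. Therefore,
\begin{equation}\label{eq:error}
D_b(w_n;g)\leq D_b(w;g)\leq\delta\|g\|^2.
\end{equation}

Let $f:=(H+P_S-z)^{-1}u_i$ and $g:=w_nf$. We have the identity
\begin{multline*}
\re\Bigl[\overline{\bigl((w_n^2f)(x)-(w_n^2f)(y)\bigr)}\,\bigl(f(x)-f(y)\bigr)\Bigr]\\
=|g(x)-g(y)|^2-\bigl(w_n(x)-w_n(y)\bigr)^2\re\bigl[\overline{f(x)}f(y)\bigr].
\end{multline*}
By the symmetry of $p_S$, we also have
\[
\re\langle w_n^2f,P_Sf\rangle=\langle g,P_Sg\rangle+\frac12\iint p_S(x,y)\bigl(w_n(x)-w_n(y)\bigr)^2\re\bigl[\overline{f(x)}f(y)\bigr]\,dx\,dy.
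\]
Test the equation $(H+P_S-z)f=u_i$ with $w_n^2f$. By these two identities, \eqref{eq:gap} and \eqref{eq:error},
\[
\re\langle g,w_nu_i\rangle\geq h_0[g]+\langle g,(V+P_S)g\rangle-\re z\,\|g\|^2-D_b(w_n;g)\geq\delta\|g\|^2.
\]
Letting $n\to\infty$, we get $\|wf\|\leq\delta^{-1}\|wu_i\|$.

On each cube $\La_k$, the function $m_R(\cdot-i)$ varies by a factor at most $2$, and $W(\cdot-i_0)$ varies by a factor at most $e$. Also $m_R(\cdot-i)=1$ on $\La_i$. Hence
\[
\sum_{k\in\LL}m_R(k-i)^{2\beta}\,W(k-i_0)^2\,\|f\|_{(k)}^2\leq C\delta^{-2}W(i-i_0)^2.
\]
By H\"older's inequality, the left-hand side of \eqref{eq:CT} is at most
\[
C\delta^{-s}W(i-i_0)^s\Bigl(\sum_{k\in\Z^d}m_R(k)^{-2s\beta/(2-s)}\Bigr)^{1-s/2}.
\]
The first condition in \eqref{eq:s} says precisely that $2s\beta/(2-s)>d$. So the last sum is at most $CR^d$. Both $R$ and $\delta^{-1}$ are bounded by a constant times a power of $\ell$, and \eqref{eq:CT} follows.
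\end{proof}

Note that $r$ may be very large, but it does not enter $K$. This is the purpose of the truncation.

\subsection{Averaging over the coupling constants}

Let $\EE_i$ denote the expectation over $q_i$, and $\EE_{ij}$ the expectation over $q_i$ and $q_j$, with all other variables fixed.

\begin{lemma}\label{le:average}
Let $A$ be a nonrandom self-adjoint operator in $L^2(\X)$. Let $\eta=\im z>0$ and $G=(A+V-z)^{-1}$. Then, for all $i,j\in\Z^d$, all $t\in(0,1)$ and all nonrandom $f,g\in L^2(\X)$,
\begin{gather}
\EE_{ij}\bigl|\langle u_if,G(u_jg)\rangle\bigr|^t\leq C_t\|f\|^t\|g\|^t,\label{eq:av1}\\
\EE_i\,\eta\|G(u_if)\|^2\leq C\|f\|^2.\label{eq:av2}
\end{gather}
The constants depend only on $\|u\|_\infty$, $\|\varrho\|_\infty$ and $t$.
\end{lemma}

\begin{proof}
Let $B$ be self-adjoint, let $U\geq0$ be bounded, and suppose that $U^{1/2}f\neq0$. For $\im\tau\leq0$, put
\[
f_\tau:=(B+\tau U-z)^{-1}U^{1/2}f,\qquad F(\tau):=\langle U^{1/2}f,f_\tau\rangle.
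\]
The function $F$ is bounded and analytic on the closed lower half-plane, and
\[
\im F(\tau)=|\im\tau|\,\|U^{1/2}f_\tau\|^2+\eta\|f_\tau\|^2>0.
\]
Thus $\|U^{1/2}f_{-\ii}\|^2\leq|F(-\ii)|\leq\|f\|\,\|U^{1/2}f_{-\ii}\|$, whence $|F(-\ii)|\leq\|f\|^2$.

For $t\in(0,1]$, the function $\re(-\ii F)^t$ is bounded and harmonic, and it is not smaller than $\cos(\pi t/2)|F|^t$. The Poisson formula at the point $-\ii$ gives
\begin{equation}\label{eq:poisson}
\int_0^1\eta\|f_\tau\|^2\,d\tau\leq2\pi\|f\|^2,\qquad
\int_0^1|F(\tau)|^t\,d\tau\leq\frac{2\pi\|f\|^{2t}}{\cos(\pi t/2)}\quad(t<1).
\end{equation}
By polarization and homogeneity, the second bound implies
\begin{equation}\label{eq:polar}
\int_0^1\bigl|\langle U^{1/2}f,(B+\tau U-z)^{-1}U^{1/2}g\rangle\bigr|^t\,d\tau\leq C_t\|f\|^t\|g\|^t.
\end{equation}

For \eqref{eq:av2}, and for \eqref{eq:av1} with $i=j$, take $U=u_i$ and $\tau=q_i$, and bound $\varrho$ by $\|\varrho\|_\infty$. If $i\neq j$, take $U=u_i+u_j$. Substitute $q_i=\tau$, $q_j=\tau+\tau'$ with $\tau\in[0,1]$, $\tau'\in[-1,1]$, and apply \eqref{eq:polar} for each fixed $\tau'$. In both cases $u_if=U^{1/2}\tilde f$ with $|\tilde f|\leq\|u\|_\infty^{1/2}|f|$, and similarly for $u_jg$.
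\end{proof}

Taking for $f$ the indicator of $\supp u_i$, we may use the lemma with $u_i$ in place of $u_if$.

\section{Proofs}\label{sec:proofs}

\subsection{Proofs of upper estimates}

\begin{proof}[Proof of Theorem~\ref{thm:FM}]
Fix $z$ with $\re z\leq2\delta$ and $\im z>0$. To deal with finite sums, set
\[
S_n:=\{i\in\LL:|i|>n\},\qquad G_n:=(H+P_{S_n}-z)^{-1},\qquad\tau_n(k):=\EE\|G_nu_0\|_{(k)}^s.
\]
Each $\tau_n(k)$ is finite, because $\|G_n\|\leq1/\im z$.

Let $S$ be the union of $S_n$ and the set of all bad points, and let $G^+:=(H+P_S-z)^{-1}$. By the resolvent identity,
\[
G_nu_0=G^+u_0+\sum_{i\in\LL,\ |i|\leq n}\one_{\{i\text{ is bad}\}}\langle u_i,G_nu_0\rangle\,G^+u_i.
\]
Take the norm $\|\cdot\|_{(k)}$ and use the subadditivity of $t\mapsto t^s$. Then multiply by $W(k)^s$ and sum over $k$. The bound \eqref{eq:CT}, with $i_0=0$, holds for every realization. Hence
\begin{equation}\label{eq:linear}
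\sum_{k\in\LL}W(k)^s\tau_n(k)\leq K+K\sum_{i\in\LL,\ |i|\leq n}W(i)^s\,\EE\bigl[\one_{\{i\text{ is bad}\}}|\langle u_i,G_nu_0\rangle|^s\bigr].
\end{equation}

Fix $i$. Let $\hat q$ be obtained from $q=(q_j)$ by replacing the variables $q_j$, $j\in\Gamma_i$, with independent copies. Let $\hat G_n$ be the corresponding resolvent, and put $g:=\hat G_nu_0$. Then
\[
\langle u_i,G_nu_0\rangle=\langle u_i,g\rangle+\sum_{j\in\Gamma_i}(\hat q_j-q_j)\bigl\langle u_i,G_n(u_j\one_{\La_i}g)\bigr\rangle.
\]
Conditionally on $\hat q$, the function $g$ is fixed, while the $q_j$, $j\in\Gamma_i$, are still i.i.d.\ with density $\varrho$. Let $t:=(1+s)/2$. Since $i\in\Gamma_i$, we can apply \eqref{eq:av1}, with $A=H_0+P_{S_n}$, to each term of the sum. This yields
\[
\EE\bigl[|\langle u_i,G_nu_0\rangle|^t\bigm|\hat q\bigr]\leq C\ell^d\|g\|_{(i)}^t.
\]
The event that $i$ is bad is independent of $\hat q$. By the conditional H\"older inequality and \eqref{eq:bad},
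\[
\EE\bigl[\one_{\{i\text{ is bad}\}}|\langle u_i,G_nu_0\rangle|^s\bigm|\hat q\bigr]\leq\vartheta_\ell\,\|g\|_{(i)}^s,\qquad
\vartheta_\ell:=C\ell^d\,2^{-(1-s/t)(\ell/4)^d}.
\]
The function $g$ has the same law as $G_nu_0$. So the expectation on the right of \eqref{eq:linear} is at most $\vartheta_\ell\tau_n(i)$.

Since $K=C\ell^N$, we have $K\vartheta_\ell\leq\frac12$ for all large $\ell$. The sum on the right of \eqref{eq:linear} is finite and can be absorbed. We obtain
\[
\sum_{k\in\LL}W(k)^s\tau_n(k)\leq2K.
\]
As $n\to\infty$, the operators $P_{S_n}$ tend to $0$ strongly, so $G_nu_0\to G(z)u_0$. The theorem now follows from Fatou's lemma and the inequality $v\leq e^{\varphi(r)}W$.
\end{proof}

From now on $\ell$ is fixed, and constants may depend on it.

\begin{proof}[Proof of Proposition~\ref{prop:measures}]
Let $J:=(-\delta,2\delta)\supset I$. For $E\in J$ and $\eta>0$, put
\[
G=G(E+\ii\eta),\qquad X_k(E,\eta):=\eta\,|\langle Gu_k,Gu_0\rangle|.
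\]
The function $E\mapsto\frac\eta\pi\langle Gu_k,Gu_0\rangle$ is the Poisson integral of $\mu_{k0}$. Testing it with continuous functions compactly supported in $J$, we get
\begin{equation}\label{eq:lsc}
|\mu_{k0}|(J)\leq\liminf_{\eta\to0+}\frac1\pi\int_JX_k(E,\eta)\,dE.
\end{equation}

Fix $k\in\LL$. Replace $q_k$ by an independent copy $\hat q_k$, and let $g:=\hat Gu_0$, where $\hat G$ is the new resolvent. Then $g$ does not depend on $q_k$, and
\[
Gu_0=g+(\hat q_k-q_k)\,G(u_k\one_{\La_k}g).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:av2},
\[
\EE_kX_k\leq CY,\qquad Y:=\sqrt\eta\,\|g\|+\|g\|_{(k)}.
\]
Without resampling, the same two inequalities give
\[
\EE_kX_k\leq CZ,\qquad Z:=\bigl(\EE_k\,\eta\|Gu_0\|^2\bigr)^{1/2}.
\]
Moreover, $\EE Z^2\leq C$, by \eqref{eq:av2} with $i=0$.

For every $A>0$, we have $\min\{Y,Z\}\leq A^{1-s}Y^s+Z^2/A$. Choose $A:=v(k)^\gamma(1+|k|)^{d+1}$. By \eqref{eq:vlarge} and the second condition in \eqref{eq:s}, $v(k)^\gamma A^{1-s}\leq v(k)^s$. Next, $\|g\|^s\leq\sum_{j\in\LL}\|g\|_{(j)}^s$, so $\EE\|g\|^s\leq C$ by Theorem~\ref{thm:FM}. As a result,
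\[
v(k)^\gamma\,\EE X_k\leq Cv(k)^s\bigl(\eta^{s/2}+\EE\|Gu_0\|_{(k)}^s\bigr)+C(1+|k|)^{-d-1}.
\]
Sum this over $|k|\leq n$, integrate over $E\in J$, and let $\eta\to0+$. By \eqref{eq:lsc}, Fatou's lemma and Theorem~\ref{thm:FM},
\[
\sum_{k\in\LL,\ |k|\leq n}v(k)^\gamma\,\EE|\mu_{k0}|(J)\leq C,
\]
where $C$ does not depend on $n$. It remains to let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $E_0:=\delta$, $I=[0,\delta]$ and $P:=P_\LL$.

\emph{1. Pure point spectrum.} By \eqref{eq:gap}, every $\psi$ in the range of $\one_I(H)$ satisfies
\begin{equation}\label{eq:observe}
3\delta\|\psi\|^2\leq\langle\psi,P\psi\rangle=\sum_{k\in\LL}|\langle u_k,\psi\rangle|^2.
\end{equation}
By Proposition~\ref{prop:measures} and translation invariance, a.s.\ $\sum_k|\mu_{kj}|(I)<\infty$ for all $j\in\LL$. Fix such a realization. Let $\Pi^c$ be the product of $\one_I(H)$ and the projection onto the continuous subspace of $H$.

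For $j\in\LL$, put $\psi_t:=e^{-\ii tH}\Pi^cu_j$. The function $t\mapsto\langle u_k,\psi_t\rangle$ is the Fourier transform of the continuous part of $\one_I\mu_{kj}$. Hence it is bounded by $|\mu_{kj}|(I)$. By Wiener's theorem, the time averages of its squared modulus tend to $0$. Averaging \eqref{eq:observe} for $\psi_t$ over time and using dominated convergence, we find that $\Pi^cu_j=0$. Thus the range of $\Pi^c$ is orthogonal to all $u_j$, $j\in\LL$. A second application of \eqref{eq:observe} shows that $\Pi^c=0$.

\emph{2. The correlator.} For $\la\in I$, put
\[
G_\la^+:=(H+P-\la)^{-1},\qquad e_i^\la:=G_\la^+u_i.
\]
Use \eqref{eq:CT} with $i_0=i$, together with the inclusion $\ell^s\subset\ell^1$. This gives a nonrandom $K'$ such that
\begin{equation}\label{eq:e}
\sum_{k\in\LL}v(k-i)\,\|e_i^\la\|_{(k)}\leq K',\qquad i\in\LL,\ \la\in I.
\end{equation}
From $(H+P-\la)\Pi_\la=P\Pi_\la$ we get $\Pi_\la=G_\la^+P\Pi_\la$. Combining this with the adjoint equality, we obtain $\Pi_\la=G_\la^+P\Pi_\la PG_\la^+$. Therefore,
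\[
\|\one_{\La_k}\Pi_\la\one_{\La_0}\|_{\rm tr}\leq\sum_{i,j\in\LL}|\mu_{ij}(\{\la\})|\;\|e_i^\la\|_{(k)}\,\|e_j^\la\|_{(0)}.
\]
Since $v(k)\leq v(k-i)v(i-j)v(j)$, the bound \eqref{eq:e} implies
\[
\sum_{k\in\LL}v(k)^\gamma\sum_{\la\in I}\|\one_{\La_k}\Pi_\la\one_{\La_0}\|_{\rm tr}\leq K'\sum_{j\in\LL}T(j,0),
\]
where
\[
T(j,n):=v(j-n)^\gamma\sum_{i\in\LL}v(i-j)^\gamma\int_I\|e_j^\la\|_{(n)}\,d|\mu_{ij}|(\la),\qquad j,n\in\LL.
\]
Translation by $j\in\LL$ leaves $P$ and the law of $H$ invariant, so $\EE T(j,0)=\EE T(0,-j)$. By \eqref{eq:e} and Proposition~\ref{prop:measures},
\[
\EE\sum_{j\in\LL}T(j,0)=\EE\sum_{n\in\LL}T(0,n)\leq K'\,\EE\sum_{i\in\LL}v(i)^\gamma|\mu_{i0}|(I)<\infty.
\]
Each $\La_k$ is a union of $\ell^d$ unit cells, and $v\leq Cv(k)$ on $\La_k$. This proves \eqref{eq:main}.

\emph{3. Consequences.} By \eqref{eq:main}, \eqref{eq:submult} and translation invariance, a.s.
\begin{equation}\label{eq:as}
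\sum_{x\in\Z^d}v(x)^\gamma Q(x,y;I)<\infty\qquad\text{for all }y\in\Z^d.
\end{equation}
Hence $v^\gamma\Pi_\la f\in L^1(\X)$ for all $\la\in I$ and all compactly supported $f\in L^2(\X)$. The functions $\Pi_\la f$ are dense in the eigenspace, and the Gram--Schmidt procedure gives the required basis. Finally, the operator $\chi_xe^{-\ii tH}\one_I(H)\chi_0$ has norm at most $1$ and trace norm at most $Q(x,0;I)$. So its squared Hilbert--Schmidt norm is at most $Q(x,0;I)$, and \eqref{eq:dyn} follows.
\end{proof}

\subsection{Proofs of lower estimates}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
Let $a_1(y):=a(y)\one_{\{|y|>1\}}$. Then
\[
H_0f=H_0'f+\|a_1\|_{L^1}f-a_1*f,
\]
where $H_0'$ is the operator \eqref{eq:H0} with the kernel $a-a_1$. Take $\zeta\in C_c^\infty(\R^d)$ with $\int\zeta\,dx=1$ if $\X=\R^d$, and $\zeta=\one_{\{0\}}$ if $\X=\Z^d$. By \eqref{A3}, the function $H_0'\zeta$ is bounded and compactly supported. For $f:=\psi*\zeta$, the eigenvalue equation gives
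\[
a_1*f=\psi*(H_0'\zeta)+\|a_1\|_{L^1}f-\bigl((\la-V)\psi\bigr)*\zeta.
\]
By \eqref{eq:submult}, both $v_*f$ and $v_*\,(a_1*f)$ are therefore integrable.

Put $v_n:=\min\{v_*,n\}$ and $A_n(x):=\int_\X a_1(y)v_n(x+y)\,dy$. Then
\begin{equation}\label{eq:An}
\Bigl|\int_\X fA_n\,dx\Bigr|=\Bigl|\int_\X v_n\,(a_1*f)\,dx\Bigr|\leq\|v_*\,(a_1*f)\|_{L^1}.
\end{equation}
By \eqref{eq:diverge}, $A_n(0)\to\infty$. By submultiplicativity, $A_n(x)\leq v_*(x)A_n(0)$.

Fix $x$. By \eqref{eq:submult}, $v_n(x+y)/v_n(y)\to1$ as $|y|\to\infty$, uniformly in $n$. On the other hand, the contribution of any bounded set of $y$ to $A_n(x)$ and to $A_n(0)$ stays bounded as $n\to\infty$. Hence $A_n(x)/A_n(0)\to1$. Divide \eqref{eq:An} by $A_n(0)$ and use dominated convergence. We get $\int\psi\,dx=\int f\,dx=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Let $\Pi:=\one_{[0,E]}(H)$. By \eqref{eq:main}, the numbers $c(x):=\EE\langle\chi_x,\Pi\chi_0\rangle$ are absolutely summable. Let $\one_L$ be the indicator of $[0,L)^d\cap\X$, $L\in\mathbb N$. By translation invariance,
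\begin{equation}\label{eq:mass}
\EE\int_\X\Pi\chi_0\,dx=\sum_{x\in\Z^d}c(x)=\lim_{L\to\infty}L^{-d}\,\EE\langle\one_L,\Pi\one_L\rangle.
\end{equation}

Take a nonzero $\zeta\in C_c^\infty((0,1)^d)$ with $0\leq\zeta\leq1$, and let $f:=\zeta(\cdot/n)$. For large $n\in\mathbb N$,
\[
\frac{h_0[f]}{\|f\|^2}\leq C\int_\X a(y)\min\Bigl\{1,\frac{|y|^2}{n^2}\Bigr\}\,dy\leq\frac E4 .
\]
Fix such an $n$. By \eqref{A2}, the event that $V\leq E/4$ on $[0,n)^d$ has probability $p_0>0$. On this event, Jensen's inequality gives
\[
\langle f,e^{-tH}f\rangle\geq\|f\|^2e^{-tE/2},\qquad t>0.
\]

The operator $e^{-tH_0}$ is the convolution with a probability measure. So $e^{-tH}$ preserves positivity, by the Trotter formula. If $L$ is a multiple of $n$, then $\one_L$ dominates a sum of $(L/n)^d$ integer translates of $f$. Consequently,
\[
\Bigl(\frac Ln\Bigr)^dp_0\|f\|^2e^{-tE/2}\leq\EE\langle\one_L,e^{-tH}\one_L\rangle\leq\EE\langle\one_L,\Pi\one_L\rangle+e^{-tE}L^d.
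\]
The limit in \eqref{eq:mass} is thus at least $n^{-d}p_0\|f\|^2e^{-tE/2}-e^{-tE}$. This number is positive for large $t$.
\end{proof}

\subsection{Proofs of general results}

Theorem~\ref{thm:upper} has been proved above, and two statements remain.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $E\leq E_0$, where $E_0$ is given by Theorem~\ref{thm:upper} with $\gamma=\frac12$. For $y\in\Z^d$, let
\[
M_y:=\int_\X\one_{[0,E]}(H)\chi_y\,dx=\sum_{\la\in[0,E]}\int_\X\Pi_\la\chi_y\,dx.
\]
By \eqref{eq:as}, the functions $\Pi_\la\chi_y$ are a.s.\ integrable and the series converges absolutely. By Proposition~\ref{prop:positive}, $\PP(M_0\neq0)>0$.

If $M_y\neq0$, then some eigenfunction $\psi=\Pi_\la\chi_y$ has a nonzero integral. Proposition~\ref{prop:mean} shows that $v_*\psi\notin L^1(\X)$. In particular,
\[
\sum_{x\in\Z^d}v_*(x)\,Q(x,0;[0,E])=\infty\qquad\text{on the event }\{M_0\neq0\}.
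\]
This proves the first claim. The event that $M_y\neq0$ for some $y$ is translation invariant. By ergodicity it has probability one, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
The kernel of $(-\Delta)^\alpha$ satisfies \eqref{A3}--\eqref{A4}. Given $p<2\alpha$, choose $p'\in(p,2\alpha)$. Then $v(x)=(1+|x|)^{p'}$ is admissible, and \eqref{B} holds with $\nu=2\alpha-p'$. Apply Theorem~\ref{thm:upper} with $\gamma=p/p'$, and decrease $E_0$, if necessary, so that $E_0<\sup\Psi$. Together with Lemma~\ref{le:spectrum}, this gives item~1. Item~2 follows from Theorem~\ref{thm:lower} with $v_*(x)=(1+|x|)^{2\alpha}$, applied along a sequence $E\to0$.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{le:spectrum}]
The symbol $\Psi$ is continuous and $\Psi(0)=0$, so the spectrum of $H_0$ contains $[0,\sup\Psi)$. Since $\Psi(\xi)\leq C(1+|\xi|^2)$, compactly supported functions (smooth ones, if $\X=\R^d$) form a core for $H_0$. Hence, for $\la\in[0,\sup\Psi)$ and $\eps>0$, there is a compactly supported $f$ in the domain of $H_0$ with $\|f\|=1$ and $\|(H_0-\la)f\|<\eps$.

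By \eqref{A2} and the Borel--Cantelli lemma, a.s.\ there exist, for each $\eps>0$, arbitrarily large cubes on which $V<\eps$. Translating $f$ into such a cube, we obtain a unit vector $\tilde f$ with $\|(H-\la)\tilde f\|<2\eps$. Thus $\la$ belongs to the spectrum of $H$.
\end{proof}

\begin{proof}[Verification of Example~\ref{ex:table}]
In each row, $v(x)=e^{c\varphi(|x|)}$ for large $|x|$. Here $\varphi$ is increasing and concave near infinity, and $\varphi(t)/t$ decreases there to $0$. Fix a large $t_0$ and redefine $\varphi(t):=t\varphi(t_0)/t_0$ on $[0,t_0]$. Then $e^{c\varphi(|x|)}$ is admissible for every $c>0$, and the validity of \eqref{eq:goal} is not affected.

If $c<1$, choose $c'\in(c,1)$. The weight $e^{c'\varphi(|x|)}$ satisfies \eqref{B} for large $|y|$, which is all that is used in the proofs once $a$ is bounded on $\{|y|\geq1\}$. In general, one may rescale the threshold $1$ in \eqref{B} to any fixed number, since \eqref{A3} controls the remaining bounded range of jumps in Lemma~\ref{le:schur} for large $R$. Theorem~\ref{thm:upper} then applies with $\gamma=c/c'$. If $c\geq1$, then $a(y)e^{c\varphi(|y|)}$ is bounded below by a positive multiple of $|y|^{-d}$ for large $|y|$. So \eqref{eq:diverge} holds, and Theorem~\ref{thm:lower} applies.
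\end{proof}

\end{document}
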